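\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{LabeledProof}[1]{\par\medskip\noindent{\bf Proof of #1: }}{\qed\par}
\newcommand{\BfPara}[1]{\par\smallskip\noindent{\bf #1.}}
\newcommand{\Opt}{\mbox{\sc Opt}}
\newcommand{\cost}{\mbox{\sc Cost}}
\newcommand{\Diam}{\mbox{\sc Diam}}
\newcommand{\Bunch}{\mbox{\sc Bunch}}

\begin{document}

\title{Universal Steiner Trees in One Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A universal Steiner tree (UST) of stretch $\sigma$ is a rooted spanning tree of a weighted graph that joins every set of terminals to the root at no more than $\sigma$ times the optimal cost. Busch, Dutta, Radhakrishnan, Rajaraman and Srinivasagopalan constructed USTs of stretch $2^{O(\sqrt{\log n})}$ for general graphs and of polylogarithmic stretch for minor-free graphs. A later randomized algorithm achieves $O(\log^7 n)$ for all graphs. These constructions build a hierarchy of partitions from the bottom up and then extract a tree from it by a separate top-down recursion.

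We give a short, self-contained proof that needs no such recursion. We maintain one rooted forest and redirect some of its parent pointers at each distance scale. The resulting algorithm is deterministic, runs in polynomial time, and achieves stretch $O(\log^5 n/\log\log n)$ on every graph, which implies all three bounds above.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper concerns the universal Steiner tree (UST) problem on graphs. The input is a weighted undirected graph $G$ on $n$ vertices with a root $r$, and we must commit to a spanning tree $T$ before any terminals are known. A terminal set $X$ is then served by the paths of $T$ from $X$ to $r$. The {\em stretch} of $T$ measures how much more this can cost than the best Steiner tree for $X$.

If $T$ may join any two vertices by a link whose length is their distance, then stretch $O(\log^2 n)$ is achievable~\cite{GHR}. The problem is harder when $T$ must be a subgraph of $G$, because the paths that realize different links may cross and form cycles. Busch et al.~\cite{BDRRS} obtained the first subpolynomial bound in this setting, $2^{O(\sqrt{\log n})}$, together with a polylogarithmic bound for minor-free graphs. The best bound we know of for general graphs is $O(\log^7 n)$, due to Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman~\cite{BCFHHR}.

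\BfPara{Motivation} The proof in~\cite{BCFHHR} has four layers. It constructs ``dangling nets'' from random shifts, solves a cluster aggregation problem by a second random process, and combines the two into a partition hierarchy. It then invokes the split-and-join theorem of~\cite{BDRRS} to turn the hierarchy into a tree. This last step, which is also used for both results of~\cite{BDRRS}, keeps all vertices of every cluster close to one another in the final tree. That is more than the problem asks for: only the cost of the paths to the root matters. Tracking this cost directly leads to a much shorter argument.

\subsection{Our results and techniques}
\label{sec:results}

We obtain both UST results of~\cite{BDRRS}, in a stronger form, from one algorithm.
\begin{itemize}
\item {\bf UST for general graphs:} For every graph and every root, a spanning tree of stretch $O(\log^5 n/\log\log n)$ can be computed in deterministic polynomial time. (Theorem~\ref{thm:main})
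\end{itemize}
The algorithm starts with the forest that has no edges and coarsens it once per scale. At each scale, every vertex proposes a shortest path to a nearby center. We install some prefixes of these paths by overwriting parent pointers, in such a way that each old tree, other than the tree of $r$, meets exactly one installed prefix. Since every vertex keeps at most one parent, any cycle that a prefix would close inside an old tree is broken automatically.
\begin{itemize}
\item {\bf Rerouting a forest:} The prefixes can be chosen so that every new path to a root switches between old trees and prefixes only $O(\log n)$ times. The cost of a terminal set grows by at most two paths for each old tree that it meets, however many terminals that tree contains. (Section~\ref{sec:reroute})
\end{itemize}
The first assertion follows from one double count and takes the place of cluster aggregation. The second follows from the inclusion~\eqref{eq:three} below and takes the place of the entire split-and-join algorithm and its analysis. These are the two new steps. The centers at all scales come from a single ranking of the vertices, which is built by standard means (Section~\ref{sec:ust}).

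\subsection{Related work}

Universal Steiner trees were introduced by Jia et al.~\cite{JLNRS}, who related them to sparse partitions. Our final summation over scales follows their argument and its version in~\cite{BDRRS}. A stretch of $\Omega(\log n)$ is unavoidable even for metrics; see~\cite{BCK}. The cluster aggregation problem is due to~\cite{BDRRS}, as is the idea of letting long shortest paths cut through the clusters of lower levels.

The closest work is~\cite{BCFHHR}, and we take two ideas from it. One is to absorb clusters along maximal unassigned prefixes of shortest paths. The other is that a shifted Voronoi partition remains sparse under small additive detours; Lemma~\ref{lem:level} is a form of this principle. Clustering by exponential shifts is due to Miller, Peng and Xu~\cite{MPX}, and Filtser~\cite{Fil} showed that it gives sparse partitions of small strong diameter.

We express the shifts through the sampling hierarchy and the bunches of Thorup and Zwick~\cite{TZ}. Derandomizations of bunches and of exponential shifts appear in~\cite{RTZ} and~\cite{GGHIR}, respectively, and we claim no novelty for Lemma~\ref{lem:rank}. Measuring progress by the number of conflicting pairs, as in Lemma~\ref{lem:conflict}, is modeled on the analyses of parallel maximal independent set algorithms in~\cite{Luby,MRSZ}. Our proofs do not invoke any of these results.

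\section{Definitions and notations}
\label{sec:defn}

Throughout, $G=(V,E,w)$ is a connected undirected graph with $n\ge2$ vertices and a root $r$. Edge lengths are positive and are scaled so that the smallest is $1$. We write $d(u,v)$ for distance in $G$, $\Diam(G)$ for the largest distance, and $\cost(H)$ for the total length of the edges of a subgraph $H$. Paths are simple and directed, and may consist of one vertex. We fix the parameters
\[
k=\lceil\log_2 n\rceil+1,\qquad \alpha=\beta=4k,\qquad \gamma=20k\alpha=80k^2 .
\]

\BfPara{Rooted forests} A {\em rooted forest} is a spanning forest $F$ of $G$ with one root in each tree, such that $r$ is one of the roots. We represent it by parent pointers. Its {\em clusters} are the vertex sets of its trees. We write $F_v$ for the path from $v$ to its root, and $F_X=\bigcup_{v\in X}F_v$ for $X\subseteq V$; unions of paths are regarded as undirected subgraphs. The {\em depth} of $F$ is $\max_v\cost(F_v)$. We let $m(F,X)$ be the number of clusters that meet $X$ and do not contain $r$.

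\BfPara{Universal Steiner trees} Let $\Opt(X)$ be the least cost of a tree in $G$ that contains $X\cup\{r\}$.

\begin{definition}[Stretch]
The stretch of a spanning tree $T$ rooted at $r$ is the maximum of $\cost(T_X)/\Opt(X)$ over all $X\subseteq V$ with $X\not\subseteq\{r\}$.
\end{definition}

\section{The rerouting problem}
\label{sec:reroute}

In this section we are given a rooted forest $F$ and, for each vertex $v$, an arbitrary path $P_v$ in $G$ that starts at $v$. A step from $y$ to $z$ is {\em guided} if $z$ is the successor of $y$ on some $P_v$. We seek a coarser forest in which each path to a root is guided except for a small total length. The proofs for this section appear in Section~\ref{proofs:reroute}.

We proceed in rounds, and in each round we install paths that share no cluster of $F$. A {\em conflict} in a family of paths is an ordered pair $(P,Q)$ of its members that visit a common cluster. We allow $P=Q$, so every nonempty family has a conflict.

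\begin{lemma}
\label{lem:conflict}
Given a family of paths, one can find in polynomial time a subfamily $I$, no two distinct members of which visit a common cluster, with the following property. If every path is cut off just before its first vertex, if any, in a cluster visited by $I$, and paths that become empty are discarded, then at most three quarters of the conflicts remain.
\end{lemma}

In Algorithm~\ref{alg:reroute} and its analysis, ``cluster'' refers to the input forest unless stated otherwise. To {\em re-root} a tree at $a$ means to reverse the pointers on the path from $a$ to the old root.

\begin{algorithm}[ht]
\caption{Rerouting a forest}
\label{alg:reroute}
\begin{algorithmic}[1]
\REQUIRE A rooted forest $F$ and a path $P_v$ starting at each vertex $v$.
\ENSURE A rooted forest $F'$.
\STATE Mark the cluster of $r$ as finished.
\WHILE{some cluster is unfinished}
  \STATE For each $v$ in an unfinished cluster, let $Q_v$ be the longest prefix of $P_v$ that avoids finished clusters.
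  \STATE Apply Lemma~\ref{lem:conflict} to the paths $Q_v$ to obtain $I$.
  \FOR{each $Q_v\in I$}
    \FOR{each cluster $C$ visited by $Q_v$}
      \STATE Let $a_C$ be the first vertex of $Q_v$ in $C$. Re-root the tree of $C$ at $a_C$, and mark $C$ as finished.
    \ENDFOR
    \STATE Set the parent of each vertex of $Q_v$ to its successor on $P_v$; if it has none, make it a root.
  \ENDFOR
\ENDWHILE
\STATE Return the forest $F'$ given by the current pointers.
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:reroute}
Let $F$ have depth at most $h$, where $h>0$. Algorithm~\ref{alg:reroute} returns in polynomial time a rooted forest $F'$ with the following properties.
\begin{enumerate}
\item[(a)] {\bf Roots:} Every root of $F'$ is $r$ or the last vertex of some $P_v$. Every cluster of $F$ lies within a cluster of $F'$.
\item[(b)] {\bf Detour:} For every vertex $x$, the unguided steps of $F'_x$ have total length less than $10kh$.
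\item[(c)] {\bf Cost:} If $F'$ has depth at most $h'$, then for every $X\subseteq V$,
\[
\cost(F'_X)\le\cost(F_X)+(h+h')\,m(F,X).
\]
\end{enumerate}
\end{lemma}

\section{Universal Steiner trees for general graphs}
\label{sec:ust}

By Lemma~\ref{lem:reroute}(c), we want shallow forests in which a terminal set of small optimal cost meets few clusters. We now choose the paths $P_v$ to achieve this. The proofs for this section appear in Section~\ref{proofs:ust}.

\subsection{The algorithm}

\begin{definition}[Ranking and bunch]
A {\em ranking} is a map $\rho:V\to\{0,\dots,k\}$ under which $r$ is the only vertex of rank $k$. The {\em bunch} of a vertex $x$ is
\[
\Bunch(x)=\{u\in V:\ d(x,u)<d(x,u')\mbox{ for all $u'$ with }\rho(u')>\rho(u)\}.
\]
\end{definition}

For every ranking we have $x\in\Bunch(x)$ and $\Bunch(r)=\{r\}$.

\begin{lemma}
\label{lem:rank}
A ranking in which every bunch has at most $\beta$ vertices can be computed in deterministic polynomial time.
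\end{lemma}

Algorithm~\ref{alg:ust} sends each vertex toward the nearest center, where each unit of rank earns a center a head start proportional to the current scale.

\begin{algorithm}[ht]
\caption{UST in one pass}
\label{alg:ust}
\begin{algorithmic}[1]
\REQUIRE A graph $G$ with root $r$.
\ENSURE A spanning tree $T$ of $G$.
\STATE Compute the ranking $\rho$ of Lemma~\ref{lem:rank}. Let $F^{-1}$ be the rooted forest with no edges.
\FOR{$i=0$ to $\ell=\lceil\log_\gamma\Diam(G)\rceil$}
  \STATE For each $v$, let $P_v$ be a shortest path from $v$ to a vertex $u$ that minimizes $d(v,u)-3\gamma^i\rho(u)$.
  \STATE Let $F^i$ be the output of Algorithm~\ref{alg:reroute} on $F^{i-1}$ and these paths.
\ENDFOR
\STATE Return $T=F^\ell$.
\end{algorithmic}
\end{algorithm}

\subsection{The analysis}

The algorithm maintains the following invariant.

\begin{lemma}
\label{lem:level}
For $-1\le i\le\ell$, the forest $F^i$ has depth at most $\alpha\gamma^i$. Moreover, whenever $d(x,v)\le\gamma^i$, the root of $v$ in $F^i$ belongs to $\Bunch(x)$.
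\end{lemma}

Summing Lemma~\ref{lem:reroute}(c) over the levels then gives the main result.

\begin{theorem}
\label{thm:main}
For every $G$ and $r$, Algorithm~\ref{alg:ust} computes in deterministic polynomial time a spanning tree of $G$ with stretch at most
\[
4\alpha\beta\gamma\,(2+\log_\gamma n)=O(\log^5 n/\log\log n).
\]
\end{theorem}

This bound is polylogarithmic, and hence also $2^{O(\sqrt{\log n})}$. It therefore contains the UST theorems of~\cite{BDRRS} for both general and minor-free graphs.

\BfPara{Remark} A strong partition hierarchy comes as a by-product. By Lemmas~\ref{lem:reroute}(a), \ref{lem:rank} and~\ref{lem:level}, the clusters of the forests $F^i$ are nested, and those of level $i$ induce subgraphs of diameter at most $2\alpha\gamma^i$. Every ball of radius $\gamma^i$ meets at most $\beta$ of them, and the ball around $r$ meets only one. Up to constants, these are the parameters obtained with randomization in~\cite{BCFHHR}.

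\section{Proofs for Section~\ref{sec:reroute}}
\label{proofs:reroute}

\begin{LabeledProof}{Lemma~\ref{lem:conflict}}
Let $N(P)$ be the set of paths in conflict with $P$, including $P$ itself. For $Q,R\in N(P)$, say that $Q$ {\em kills} the conflict $(P,R)$ if $P$ first reaches a cluster visited by $Q$ no later than it first reaches a cluster visited by $R$. In that case, putting $Q$ into $I$ destroys the conflict, since what remains of $P$ shares no cluster with $R$.

For any $Q,R\in N(P)$, either $Q$ kills $(P,R)$ or $R$ kills $(P,Q)$. So if $\kappa(Q)$ is the number of conflicts killed by $Q$, then
\[
\sum_Q\kappa(Q)\ \ge\ \frac12\sum_P|N(P)|^2\ =\ \frac12\sum_Q\sum_{P\in N(Q)}|N(P)| .
\]
Hence some $Q$ satisfies $\kappa(Q)\ge\frac12\sum_{P\in N(Q)}|N(P)|$. Put this $Q$ into $I$ and delete $N(Q)$ from the family. The deletion removes at most $2\sum_{P\in N(Q)}|N(P)|$ conflicts, including all those killed by $Q$. Thus $Q$ kills at least a quarter of the conflicts removed.

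Repeat on the remaining paths, which are still uncut, recomputing $N$ and $\kappa$ each time, until no path is left. No two chosen paths conflict. Each original conflict is removed in exactly one step, so the members of $I$ together kill at least a quarter of all conflicts.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:reroute}}
Call each iteration of the while loop a round. The paths $Q_v$ of one round arise from those of the previous round by the cutting described in Lemma~\ref{lem:conflict}. There are at most $n^2$ conflicts at the start, and $n^2(3/4)^{5(k-1)}<n^2\,4^{-(k-1)}\le1$. So all clusters are finished after at most $5(k-1)$ rounds, and the running time is polynomial.

The pointers in the cluster of $r$ never change; we say that it finishes in round $0$. Every other cluster $C$ is visited by exactly one chosen prefix $Q$ during the whole run, and its pointers change only when $Q$ is installed. Follow the final pointers from a vertex $x\in C$. The walk has three stages.
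\begin{enumerate}
\item It follows the path of $F$ from $x$ toward $a_C$ until it first meets $Q$, which happens at $a_C$ at the latest. This part lies in $F_x\cup F_{a_C}$ and has length at most $2h$.
\item It follows $Q$, by guided steps, to the last vertex of $Q$.
\item If that vertex ends the path $P_v$ of which $Q$ is a prefix, it is a root. Otherwise, by the maximality of $Q$, one more guided step leads into a cluster finished in an earlier round.
\end{enumerate}
By induction on $t$, the walk from any vertex finished in round $t$ ends at $r$ or at the last vertex of some $P_v$, and its unguided steps have total length at most $2h(t+1)$. So the pointers define a rooted forest. All vertices of $C$ reach the last vertex of $Q$ and therefore share a root. This proves (a), and (b) follows because $t+1<5k$.

For (c), note that the walk from $x$ meets $Q$ inside $C$, hence at or after $a_C$. From there on it is part of the walk from $a_C$. Therefore
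\begin{equation}
\label{eq:three}
F'_x\ \subseteq\ F_x\cup F_{a_C}\cup F'_{a_C}\qquad\mbox{for all }x\in C .
\end{equation}
The last two paths depend only on $C$ and together cost at most $h+h'$. In the cluster of $r$ we have $F'_x=F_x$. Taking the union over $x\in X$ gives (c).
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:ust}}
\label{proofs:ust}

\begin{LabeledProof}{Lemma~\ref{lem:rank}}
We choose sets $V\setminus\{r\}=A_0\supseteq A_1\supseteq\dots\supseteq A_k$ in turn. Given $A_j$ and a vertex $x$, list $A_j$ by increasing distance from $x$, with ties broken in a fixed way. Let $b_j(x)$ be the length of the longest initial segment of this list that avoids $A_{j+1}$. Define
\[
\Psi_j=4^j|A_j|+\sum_{x\in V}(3/2)^{\,b_0(x)+\dots+b_{j-1}(x)} .
\]
Suppose that each vertex of $A_j$ joins $A_{j+1}$ on an independent fair coin toss. Then $b_j(x)$ is a truncated geometric variable, so the expectation of $(3/2)^{b_j(x)}$ is at most $\sum_{t\ge0}2^{-t-1}(3/2)^t=2$. The expectation of $|A_{j+1}|$ is $|A_j|/2$. Hence $\mathbb{E}[\Psi_{j+1}]\le2\Psi_j$.

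Now fix the coins one at a time, never increasing the conditional expectation of $\Psi_{j+1}$. This takes polynomial time, because each event $b_j(x)=t$ simply prescribes the outcomes of certain coins. We obtain $\Psi_{j+1}\le2\Psi_j$.

Since $\Psi_0<2n\le2^k$, we end with $\Psi_k<4^k$. It follows that $A_k=\emptyset$ and, as $(3/2)^4>4$, that $\sum_j b_j(x)<4k$ for every $x$. Give rank $j$ to the vertices of $A_j\setminus A_{j+1}$ and rank $k$ to $r$. A member of $\Bunch(x)$ of rank $j<k$ is strictly closer to $x$ than every vertex of $A_{j+1}$, so there are at most $b_j(x)$ such members. Including $r$, the bunch has at most $4k=\beta$ vertices.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:level}}
We use induction on $i$. The forest $F^{-1}$ has depth $0$. If $d(x,v)\le\gamma^{-1}<1$, then $v=x$, and this vertex is its own root and lies in $\Bunch(x)$.

Let $i\ge0$, put $\Delta=\gamma^i$, and define
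\[
\phi(v)=\min_{u\in V}\bigl(d(v,u)-3\Delta\rho(u)\bigr).
\]
Then $\phi\le0$, and $|\phi(y)-\phi(z)|\le d(y,z)$ for all $y,z$. If $P_v$ ends at $u$ and $y$ lies on $P_v$, then
\[
\phi(y)\ \ge\ \phi(v)-d(v,y)\ =\ d(y,u)-3\Delta\rho(u)\ \ge\ \phi(y),
\]
so equality holds throughout. Thus a guided step decreases $\phi$ by exactly its length, and $\phi(u)=-3\Delta\rho(u)$ at the last vertex $u$ of $P_v$. The same identity holds for $u=r$, since $r$ has the largest rank. By Lemma~\ref{lem:reroute}(a), it holds at every root of $F^i$.

Now let $v$ be any vertex and let $u$ be its root in $F^i$. Sum the quantity $w(y,z)+\phi(z)-\phi(y)$ over the steps $y\to z$ of $F^i_v$. A guided step contributes $0$, and any other step contributes at most twice its length. By the induction hypothesis and Lemma~\ref{lem:reroute}(b), the unguided steps have total length less than $10k\alpha\gamma^{i-1}=\Delta/2$. The sum telescopes, and we get
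\begin{equation}
\label{eq:near}
\cost(F^i_v)-3\Delta\rho(u)\ <\ \phi(v)+\Delta .
\end{equation}
In particular, $\cost(F^i_v)<(3k+1)\Delta\le\alpha\Delta$, which is the depth bound.

Finally, suppose that $d(x,v)\le\Delta$, so that $d(x,u)\le\Delta+\cost(F^i_v)$. For every $u'$ with $\rho(u')\ge\rho(u)+1$, inequality~\eqref{eq:near} gives
\begin{align*}
d(x,u)-3\Delta\rho(u)\ &<\ \phi(v)+2\Delta\ \le\ \phi(x)+3\Delta\\
&\le\ d(x,u')-3\Delta\rho(u')+3\Delta\ \le\ d(x,u')-3\Delta\rho(u).
\end{align*}
Hence $d(x,u)<d(x,u')$, and so $u\in\Bunch(x)$.
\end{LabeledProof}

\begin{LabeledProof}{Theorem~\ref{thm:main}}
The number of levels is polynomial in the length of the input, and each level takes deterministic polynomial time. Since $\Bunch(r)=\{r\}$, Lemma~\ref{lem:level} shows that every vertex within distance $\gamma^i$ of $r$ has root $r$ in $F^i$. In particular, $T=F^\ell$ is a spanning tree rooted at $r$.

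Fix $X\not\subseteq\{r\}$, and write $W=\Opt(X)$ and $m_i=m(F^i,X)$. Lemma~\ref{lem:reroute}(c) and the depth bounds give
\[
\cost(T_X)\ \le\ 2\alpha\gamma\sum_{i=-1}^{\ell-1}\gamma^i m_i .
\]
We split the sum into three ranges.
\begin{itemize}
\item If $\gamma^i\ge W$, then all of $X$ is within distance $\gamma^i$ of $r$, so $m_i=0$.

\item If $W/n<\gamma^i<W$, let $Y$ be a maximal subset of $X$ whose pairwise distances exceed $\gamma^i$. We have $|Y|\gamma^i\le2W$. This is immediate if $|Y|=1$, and otherwise it holds because a closed walk around the optimal tree has length $2W$ and visits all of $Y$. Every terminal is within distance $\gamma^i$ of some $y\in Y$, so its root in $F^i$ lies in $\Bunch(y)$. Hence $m_i\le\beta|Y|$ and $\gamma^im_i\le2\beta W$. There are at most $1+\log_\gamma n$ levels in this range.

\item If $\gamma^i\le W/n$, we use $m_i\le n$. By summing a geometric series, these levels contribute at most $2W$ in total.
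\end{itemize}
Altogether, $\cost(T_X)\le4\alpha\beta\gamma(2+\log_\gamma n)\,W$. The asymptotic bound follows from $\alpha\beta\gamma=O(\log^4n)$ and $\gamma=\Theta(\log^2n)$.
\end{LabeledProof}

\section{Conclusions}

One bottom-up pass over a rooted forest yields a deterministic UST of stretch $O(\log^5n/\log\log n)$ in every graph. The proof is short because it follows the cost of the paths to the root from one level to the next, and never has to control distances between pairs of vertices in the final tree.

A gap to the $\Omega(\log n)$ lower bound remains. Two of our logarithmic factors come from the ratio $\gamma$ between consecutive scales, which pays for both the number of ranks and the number of rerouting rounds. It would be interesting to know whether these two losses can be merged, and whether spanning trees can match the $O(\log^2n)$ stretch known for metrics.

\end{document}
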